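\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheoremstyle{restated}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#1\thmnote{ #3}}
\theoremstyle{restated}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\typeF}{\mathtt{F}}
\DeclareMathOperator{\homol}{H}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sd}{sd}
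\DeclareMathOperator{\cone}{Cone}

\title{An $\ell^2$-invisible group of type $\typeF$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact non-positively curved cube complex of dimension three on whose universal cover the $\ell^2$-Laplacian is invertible in every degree. Hence the zero-in-the-spectrum conjecture does not extend from closed aspherical manifolds to finite aspherical complexes. This answers a question of L\"uck.

The fundamental group can be made to contain that of any given compact non-positively curved square complex, and to have no unreduced $\ell^p$-cohomology for all $p$ in any given compact subset of $(1,\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

The universal cover of a closed Riemannian manifold, or of a finite cell complex, carries a Laplacian in every degree, acting on square-integrable forms or on square-summable chains. The kernels of these operators are measured by the $\ell^2$-Betti numbers, and they often all vanish, for instance when the space fibres over the circle. It is much harder for all the Laplacians to be invertible. The \emph{zero-in-the-spectrum conjecture}, which goes back to Gromov \cite{Gromov1986,Gromov1993}, predicts that this never happens for a closed aspherical manifold. It holds for non-positively curved manifolds, and more generally when the fundamental group satisfies the strong Novikov conjecture; see \cite{Lott1996} and \cite[Chapter 12]{Lueck2002}.

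Lott \cite{Lott1996} asked whether either hypothesis, being aspherical or being a manifold, is needed. Farber--Weinberger \cite{FarberWeinberger2001} showed that the first one is. They attached cells to a presentation complex of a product of three free groups, and obtained a finite three-dimensional complex with invertible Laplacians, and from it closed manifolds with the same property. Higson--Roe--Schick \cite{HigsonRoeSchick2001} extended the method to other groups. These spaces are not aspherical.

If we keep asphericity and drop the second hypothesis instead, we arrive at a problem about groups. A group $G$ is \emph{$\ell^2$-invisible} if $\homol_n(G;\mathcal N(G))=0$ for all $n$, where $\mathcal N(G)$ is the group von Neumann algebra. When $G$ is of type $\typeF$, that is, has a finite classifying space, this says precisely that the Laplacians on the universal cover of that space are invertible. L\"uck \cite[Remark 12.4]{Lueck2002} asked whether a group of type $\typeF$ can be $\ell^2$-invisible. The closest result is due to Sauer--Thumann \cite{SauerThumann2014}, who found $\ell^2$-invisible groups of type $\typeF_\infty$, Thompson's group $V$ among them; see also \cite{Thumann2016}. Their argument relies on direct products of arbitrarily many non-amenable subgroups, which force infinite cohomological dimension. A recent discussion, with new obstructions to invisibility, can be found in \cite{BaderEtAl2026}.

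We answer the question, and do so within the class of cubulated groups.

\begin{thmx}\label{main}
There exists a compact connected non-positively curved cube complex $Y$ of dimension three such that zero does not lie in the spectrum of the Laplacian on the $\ell^2$-chains of $\widetilde Y$ in any degree. The group $\pi_1(Y)$ is of type $\typeF$ and $\ell^2$-invisible.
\end{thmx}

This is a special case of a more flexible statement. We write $r'$ for the exponent conjugate to $r$. All homology and cohomology with $\ell^p$-coefficients is unreduced.

\begin{thmx}\label{main lp}
Let $W$ be a compact connected non-positively curved cube complex of dimension at most two, and let $r\in(1,2]$. The cubical subdivision of $W$ admits a local isometry to a compact connected non-positively curved cube complex $Y$ of dimension three such that $G=\pi_1(Y)$ satisfies
\[
\homol_n(G;\ell^p(G))=0=\homol^n(G;\ell^p(G))
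\]
for all $n$ and all $p\in[r,r']$.
\end{thmx}

Our results do not decide the conjecture for closed aspherical manifolds. They do show that asphericity cannot be traded for high connectivity.

\begin{corx}\label{main manifold}
For every $d\geqslant 6$ there exists a closed Riemannian $d$-manifold whose universal cover is $(d-4)$-connected and does not have zero in the spectrum of the Laplacian on forms of any degree.
\end{corx}

\subsection*{Outline of the arguments}

The guiding idea comes from the work of Fisher--Italiano--Kielak \cite[Section 3]{FisherItalianoKielak2025} on Novikov homology. They witness the vanishing of homology by a chain contraction, which then kills cohomology too. They rewrite the contraction in terms of finite matrices and a geometric series $\sum A^n$, and by inspecting the coefficients of the series they move it to another coefficient ring. In their case the point is that only finitely many primes occur in the denominators. We apply the same reasoning to the absolute values of the coefficients. We arrange for a large denominator $N$ to occur, and as a result the series converges in operator norm, and not merely formally.

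We work with cube complexes in which some edges are infinite rays. A parallelism class of rays, called an \emph{exit}, behaves homologically like a cone on its cross-section. It is easy to make a two-dimensional complex $W$ acyclic by adding exits (Lemma~\ref{completion}). The key step is to do so in such a way that the new exits have universally bounded size, and the null-homotopy of $W$ is spread over about $N$ of them, with coefficients about $1/N$ (Proposition~\ref{thin}). To this end we take $N$ copies of one solution, and remove the resulting cycles by replacing $N$ parallel discs with a sphere with $N$ holes.

We then close the exits. Since their cross-sections come from a finite list, we may take the solution for each member $W$ of the list, and plug every exit into the matching copy of $W$. The homology of the resulting graph of spaces is governed by an operator $\id-A$, where $A$ moves chains one step forward in the Bass--Serre tree. For $p=2$ the norm of $A$ is of order $1/\sqrt N$ (Proposition~\ref{closing}). Exits cross one another, and so we colour them and close one colour at a time.

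Three further ingredients are borrowed. Computing homology from ascending links is the Morse theory of Bestvina--Brady \cite{BestvinaBrady1997}. Gluing walls colour by colour is modelled on Agol's argument \cite{Agol2013}. The norm estimate is the usual proof of Haagerup's inequality \cite{Haagerup1979} for words of length one.

\section{Preliminaries}

\subsection{Simplicial complexes}\label{sec simplicial}

The \emph{degree} of a vertex of a simplicial complex is the number of simplices containing it; in particular, it is positive. A simplicial complex is \emph{$\Q$-acyclic} if it is non-empty and its reduced rational homology vanishes.

We will repeatedly use the following elementary facts. Full subcomplexes of flag complexes are flag. Links and stars of simplices in a flag complex are full. If two flag complexes are glued along a subcomplex that is full in both, then the union is flag, and both complexes are full in it.

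For a subcomplex $I\subseteq J$, let $\sd_I J$ be the barycentric subdivision of $J$ relative to $I$. Its vertices are those of $I$ and the barycentres $b_\sigma$ of the simplices $\sigma\notin I$. Its simplices are the sets $\alpha\cup\{b_{\sigma_1},\dots,b_{\sigma_m}\}$, where $\alpha$ is a possibly empty simplex of $I$ and $\alpha\subset\sigma_1\subset\dots\subset\sigma_m$. Hence $I$ is full in $\sd_I J$, and if $I$ is flag then so is $\sd_I J$.

\subsection{Directed complexes}

A \emph{cell} is a product $[0,1]^a\times[0,\infty)^b$. Its faces are obtained by setting some of the bounded coordinates to $0$ or $1$, and some of the unbounded ones to $0$. One-dimensional cells are called \emph{edges} or \emph{rays}, and they are directed by their coordinate. The origin of a cell is its \emph{source}.

\begin{dfn}
A \emph{directed complex} is a connected space obtained from finitely many cells by identifying faces via isometries that preserve directions, such that
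\begin{enumerate}
\item the link of every vertex is a flag simplicial complex;
\item there is no directed cycle of edges.
\end{enumerate}
A \emph{morphism} is a map that sends cells isometrically onto cells, preserves directions, and embeds the link of every vertex as a full subcomplex. A subcomplex is \emph{locally convex} if its inclusion is a morphism.
\end{dfn}

Cutting all unbounded coordinates at $1$ turns a directed complex into a homotopy equivalent non-positively curved cube complex, and morphisms into local isometries. Therefore directed complexes are aspherical and morphisms are $\pi_1$-injective \cite[II.4.1, II.4.14 and II.5.20]{BridsonHaefliger1999}.

The \emph{ascending link} $L_v$ of a vertex $v$ is the full subcomplex of its link spanned by the edges and rays that start at $v$. Cells with source $v$ correspond to simplices of $L_v$, the empty one included.

\subsection{Exits}

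Two rays are \emph{parallel} if they are opposite sides of a cell $[0,1]\times[0,\infty)$. An \emph{exit} is a class of the equivalence relation that this generates. Every unbounded coordinate of a cell determines an exit, and we say that the cell \emph{belongs} to this exit. Two exits \emph{cross} if they are determined by two different coordinates of one cell. From now on we require of every directed complex that no exit crosses itself.

The open cells belonging to an exit of $X$ form a product $V\times(0,\infty)$, where $V$ is a directed complex with $\dim V<\dim X$. We use the same letter $V$ for the exit and for this cross-section. The product is attached to the rest of $X$ by a morphism $V\to X$. The \emph{size} of the exit is the number of cells of $V$.

A \emph{colouring} assigns to every exit an element of $\{1,\dots,k\}$ so that crossing exits get different colours. The number $k$ will be fixed after Proposition~\ref{thin}. A \emph{coloured complex} is a directed complex with a colouring, and morphisms of coloured complexes must preserve colours. The cross-section of an exit of colour $i$ inherits a colouring in which $i$ does not occur.

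Let $V$ be an exit of a coloured complex $X$, and let $g\colon V\to X'$ be a morphism. To \emph{close} $V$ along $g$ is to replace $V\times[0,\infty)$ by $V\times[0,1]$, and to attach $V\times\{1\}$ to $X'$ via $g$. The only effect on links is that cones are attached along full subcomplexes at vertices of $X'$. Thus links remain flag, and the old links are full in the new ones.

\subsection{Chain contractions}\label{sec contractions}

We fix $r\in(1,2]$ for the rest of the paper.

For a directed complex $X$, let $C(X)$ be the chain complex of complex-valued $\ell^p$-functions on the oriented cells of the universal cover $\widetilde X$. The boundary of a cell is the usual signed sum of its faces; a ray has just one face. We treat all $p\in[r,r']$ at once. Thus a \emph{bounded operator} is a $\pi_1(X)$-equivariant matrix $A$, indexed by cells, such that
\[
\|A\|=\sup_{p\in[r,r']}\|A\|_{\ell^p\to\ell^p}<\infty.
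\]
A finite matrix over $\C\pi_1(X)$ is bounded, with norm at most the sum of the $\ell^1$-norms of its entries.

\begin{dfn}
A directed complex $X$ is \emph{invisible} if $C(X)$ admits a bounded chain contraction.
\end{dfn}

When an ambient complex $X$ is understood and $Z\to X$ is a morphism, $C(Z)$ will stand for the chains on the pullback of $\widetilde X$ to $Z$. The pullback is a disjoint union of copies of $\widetilde Z$. Equivariant operators defined over $\widetilde Z$ extend to it diagonally, with the same norm.

The mapping cone of a bounded chain map $a\colon C'\to C$ has differential $(x,y)\mapsto(\partial x+ay,-\partial y)$. As in any additive category, $\cone(a)$ has a bounded contraction if and only if $a$ is a homotopy equivalence with bounded inverse and homotopies.

\section{Main tools}

In this section, a constant is \emph{absolute} if it depends on nothing, not even on $k$.

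\subsection{Acyclic links}

\begin{lem}\label{link}
There is an absolute constant $c_0$ with the following property. Let $I$ be a finite flag complex of dimension at most two with $\homol_2(I;\Q)=0$. Then $I$ lies in a finite two-dimensional $\Q$-acyclic simplicial complex $J$ such that, in $L=\sd_I\sd_I J$,
\begin{enumerate}
\item every vertex outside $I$ has degree at most $c_0$;
\item the degree of every vertex of $I$ is at most $c_0$ times its degree in $I$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D$ be a large square grid, triangulated by diagonals. For the vertices $u$ of $I$, choose disjoint paths $P_u$ in the bottom row of $D$, where $P_u$ has one vertex $x(u,e)$ for every edge $e$ at $u$, and one further vertex. For every edge $e=uv$, join $x(u,e)$ to $x(v,e)$ by a path $P_e$ that goes up a column, along a row reserved for $e$, and down a column. Every vertex of $D$ lies on at most two of the paths $P_e$.

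Let $J_0$ be the union of $I$, $D$, and the cones $u*P_u$. The union of $D$ and the cones is contractible, and meets $I$ in its vertex set. Hence $J_0$ is connected, $\homol_2(J_0;\Q)=0$, and $\homol_1(J_0;\Q)$ is spanned by the embedded cycles $\gamma_e$ that go from $u$ to $x(u,e)$, along $P_e$, on to $v$, and back along $e$. Choose a basis among these cycles, and attach a disc along each of its members. We triangulate the disc by a collar of its boundary followed by a zigzag, so that the boundary is full and the degrees are absolutely bounded. The resulting complex $J$ is $\Q$-acyclic.

Both degree bounds hold in $J$, for some absolute constant, and every simplex of $J$ outside $I$ has a vertex outside $I$. Such bounds survive relative subdivision, at the cost of a larger absolute constant.
\end{proof}

Note that $L$ is flag and $I$ is full in $L$. Moreover, for a triangle $\sigma$ of $J$ that is not in $I$, the star of $b_\sigma$ in $L$ is a disc in the interior of $\sigma$, and its boundary has length between $4$ and $12$.

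\subsection{Completions}

\begin{lem}\label{morse}
If all ascending links of a directed complex $X$ are $\Q$-acyclic, then the complex of finitely supported rational chains on $\widetilde X$ is contractible over $\Q\pi_1(X)$. In particular, $X$ is invisible.
\end{lem}
\begin{proof}
Order the vertices of $X$ so that every edge points forwards. For each vertex $v$, the cells whose source is not earlier than $v$ span a subcomplex. The successive quotients of this filtration are, up to a shift, the augmented chain complexes of the ascending links tensored with $\Q\pi_1(X)$. Hence we have an exact finite complex of finitely generated free modules, and such a complex is contractible.
\end{proof}

Given an inclusion $X\subseteq X'$, we call an exit of $X'$ \emph{new} if it contains no ray of $X$.

\begin{lem}\label{completion}
Let $X$ be a directed complex of dimension at most three with $\homol_2(L_v;\Q)=0$ for every vertex $v$. Then $X$ is a locally convex subcomplex of a three-dimensional directed complex $\widehat X$ with the same compact cells, such that
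\begin{enumerate}
\item\label{c acyclic} all ascending links of $\widehat X$ are $\Q$-acyclic;
\item\label{c exits} distinct exits of $X$ remain distinct in $\widehat X$, and they cross in $\widehat X$ only if they cross in $X$;
\item\label{c size} the size in $\widehat X$ of an exit of $X$ is bounded in terms of its size in $X$ alone, and the new exits have absolutely bounded size.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L$ be a flag complex each of whose vertices is declared to be an edge or a ray. Take one factor $[0,1]$ or $[0,\infty)$ for every vertex, and let $K(L)$ be the union of the coordinate cells of the product that are spanned by simplices of $L$. Its vertices correspond to the simplices $\alpha$ of $L$ that consist of edges, the empty one included. The link at such a vertex is $\alpha*\lk_L(\alpha)$, and the ascending link is $\lk_L(\alpha)$. The exits of $K(L)$ correspond to the rays among the vertices of $L$, and two of them cross precisely when they are adjacent in $L$.

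For a vertex $v$ of $X$, the natural map $K(L_v)\to X$ is a morphism. Indeed, the link of the cube $\alpha$ in $X$ can be read off at any of its corners, and $\lk_{L_v}(\alpha)$ is full in it. Hence $\alpha*\lk_{L_v}(\alpha)$ is full in the star of $\alpha$ at the corner opposite to $v$, and that star is full in the link of the corner.

We process the vertices of $X$ in an order in which every edge points forwards. When we reach $v$, we apply Lemma~\ref{link} to the current ascending link $I$ of $v$, declare all vertices of $L$ outside $I$ to be rays, and glue $K(L)$ to the current complex along $K(I)$. Both maps from $K(I)$ are morphisms. So links remain flag, and the old complex is locally convex in the new one. No compact cell is added.

This step turns the ascending link of $v$ into $L$, and does not affect the ascending links of earlier vertices. To those of later vertices it only adds parts of complexes $\lk_L(\alpha)$ with $\alpha\neq\varnothing$, and hence no triangles. The condition on $\homol_2$ therefore persists, the process can continue, and at the end \eqref{c acyclic} holds.

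Since $I$ is full in $L$, a step adds no rays to existing exits, and neither merges them nor makes them cross. The exits that it creates do not cross themselves. This gives \eqref{c exits}.

A simplex of $L$ containing a given ray accounts for at most four cells of $K(L)$ belonging to the exit of that ray. Thus an exit has size at most $4c_0$ when it is created. An existing exit $V$ grows only when we process a vertex at which one of its rays starts. The degrees in $I$ of the rays of $V$ sum to at most the size of $V$, so this size is multiplied by at most $1+4c_0$. The number of rays of $V$ does not change, and is at most the initial size of $V$. This proves \eqref{c size}.
\end{proof}

We call the complex $\widehat X$ just constructed a \emph{completion} of $X$.

\subsection{Fillings of small weight}

For an exit $V$ of $X$, let $P_V$ be the coordinate projection of $C(X)$ onto the lifts of the cells belonging to $V$.

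\begin{dfn}\label{filling}
Let $W$ be a coloured complex of dimension at most two. A \emph{filling} of $W$ consists of an invisible three-dimensional coloured complex $X\supseteq W$ and a bounded operator $h\colon C(W)\to C(X)$ of degree one, such that
\begin{enumerate}
\item the inclusion $W\to X$ is a morphism and is injective on exits;
\item\label{f sink} every edge or ray that starts in $W$ lies in $W$;
\item $\partial h+h\partial$ is the inclusion $C(W)\to C(X)$.
\end{enumerate}
The \emph{size} of the filling is the largest size of a new exit, and its \emph{weight} is
\[
\nu(h)=\Big(\sum_{V\text{ new}}\|P_Vh\|^r\Big)^{1/r}.
\]
\end{dfn}

\begin{prop}\label{thin}
There is an absolute constant $c$ such that, provided $k>2c$, every coloured complex $W$ of dimension at most two has fillings of size at most $c$ and arbitrarily small weight.
\end{prop}
\begin{proof}
We ignore colours until the last step. Let $X_1$ be a completion of $W$. The ascending links of $W$ have no triangles, and so Lemma~\ref{link} was applied at each vertex $v$ to a graph $I_v$. Write $J_v$ for the resulting $\Q$-acyclic complex, of which the ascending link of $v$ in $X_1$ is a subdivision.

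For a triangle $\sigma$ of $J_v$, let $\gamma_\sigma$ be the link of $b_\sigma$. All vertices of the star of $b_\sigma$ are rays that were created when $v$ was processed, and none of them is adjacent to an edge ending at $v$. Hence $b_\sigma$ is an exit consisting of a single ray, and the cells belonging to it are orthants with source $v$.

\smallskip
\emph{Step 1: the complex.}
Fix $N\geqslant 2$, and glue $N$ copies of $X_1$ along $W$. Since $W$ is locally convex, this is a directed complex. For every $v$ and every triangle $\sigma$ of $J_v$, let $\Sigma_\sigma$ be an oriented sphere with $N$ holes whose oriented boundary is the union of the $N$ copies of $\gamma_\sigma$. We triangulate it with absolutely bounded degrees, by placing $N$ identical pieces in a row. After subdividing relative to the boundary, $\Sigma_\sigma$ is flag and its boundary is full.

Now delete all cells belonging to the $N$ copies of $b_\sigma$, and attach an orthant at $v$ for every simplex of $\Sigma_\sigma$ not in the boundary. In the link of $v$, this removes $N$ vertices and glues in $\Sigma_\sigma$. The copies of $\gamma_\sigma$ are full, disjoint, and pairwise non-adjacent, so the link stays flag. Doing this for all $v$ and $\sigma$ gives a directed complex $X'$ in which $W$ is locally convex.

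We claim that the ascending links of $X'$ have no rational $2$-cycles. Every triangle of the ascending link of $v$ lies in exactly one of the surfaces $S_\sigma$, where $S_\sigma$ is the union of $\Sigma_\sigma$ and the $N$ punctured copies of $\sigma$. The interior of $S_\sigma$ is connected, and each of its interior edges lies in exactly two triangles of the link. A $2$-cycle is therefore of the form $\sum_\sigma\lambda_\sigma[S_\sigma]$. Projecting its boundary to the $1$-skeleton of $J_v$ gives
\[
N\,\partial\Big(\sum_\sigma\lambda_\sigma\sigma\Big)=0.
\]
Since $J_v$ is $\Q$-acyclic, every $\lambda_\sigma$ vanishes, as claimed.

We may thus take a completion $X_2$ of $X'$. It is invisible by Lemma~\ref{morse}. By Lemma~\ref{completion}, the exits of $X_1$ that are new with respect to $W$ have absolutely bounded size. The same holds in $X'$, by the bound on the degrees in $\Sigma_\sigma$, and then in $X_2$, by Lemma~\ref{completion} again. Let $c$ be the resulting absolute bound. No step has merged exits of $W$ or made them cross.

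\smallskip
\emph{Step 2: the null-homotopy.}
The complexes $W$, $X_1$ and $X_2$ have the same compact cells, and so the same fundamental group $\pi$. Among the finitely supported rational chains on $\widetilde X_1$, consider the free $\Q\pi$-subcomplex $B$ generated by
\begin{itemize}
\item the cells that belong to no exit $b_\sigma$, and
\item for every $\sigma$, the coherently oriented sum $o_\sigma$ of the three-dimensional orthants around the ray $b_\sigma$.
\end{itemize}
The quotient by $B$ is a direct sum of shifted augmented chain complexes of circles, each divided by its fundamental class, and so it is exact. By Lemma~\ref{morse}, the complex $B$ is exact as well, and hence contractible. It contains the chains of $W$; let $h_1$ be the restriction to them of a contraction of $B$. Note that $h_1$ does not depend on $N$.

Define a $\Q\pi$-linear map $\Theta\colon B\to C(X_2)$ by sending a generator of the first kind to the average of its $N$ copies, and $o_\sigma$ to $1/N$ times the oriented sum of the orthants over the triangles of $\Sigma_\sigma$. By the choice of $\partial\Sigma_\sigma$ this is a chain map, and it is the identity on the chains of $W$. Thus $h_2=\Theta h_1$ is a null-homotopy of the inclusion $C(W)\to C(X_2)$.

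View $h_2$ as a matrix over $\Q\pi$ with one row for every cell of $X_2$. There is a constant $M$, depending on $X_1$ and $h_1$ but not on $N$, such that at most $MN$ rows are non-zero, and such that the $\ell^1$-norms of the entries in the row of any cell outside $W$ sum to at most $M/N$. A new exit $V$ involves at most $c$ rows, all outside $W$, and so $\|P_Vh_2\|\leqslant cM/N$. Moreover, $P_Vh_2\neq0$ for at most $3MN$ exits. Therefore
\[
\nu(h_2)\leqslant(3MN)^{1/r}\,\frac{cM}{N},
\]
which tends to $0$ as $N\to\infty$, because $r>1$.

\smallskip
\emph{Step 3: collar and colours.}
Let $X$ be obtained by attaching $W\times[0,1]$ to $X_2$ along $W\times\{0\}$, and from now on identify $W$ with $W\times\{1\}$. This secures Definition~\ref{filling}\eqref{f sink}. Collapsing the collar is a bounded homotopy equivalence, so $X$ is invisible. Let $h$ be the sum of $h_2$ and the prism operator of the collar. No cell of the collar belongs to a new exit, whence $\nu(h)=\nu(h_2)$.

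Finally, every new exit crosses at most $2c$ others. As $k>2c$, we may extend the colouring of $W$ to $X$ by colouring the new exits one at a time.
\end{proof}

From now on we fix $k=2c+1$.

\section{Closing the exits}

We will prove the following statement by induction on $i\in\{1,\dots,k\}$.

\begin{itemize}
\item[$(\ast_i)$] \emph{Every coloured complex of dimension at most two with no exits of colour at most $i$ admits a morphism, injective on exits, to an invisible three-dimensional coloured complex with no exits of colour at most $i$.}
\end{itemize}

\subsection{Earlier colours}

\begin{lem}\label{caps}
Suppose that $(\ast_j)$ holds for all $j<i$. There is a constant $s_i$ such that every coloured complex $W$ of dimension at most two with no exits of colour at most $i$ has fillings of size at most $s_i$ and arbitrarily small weight that have no exits of colour less than $i$.
\end{lem}
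\begin{proof}
We start with a filling given by Proposition~\ref{thin}, and remove the colours $j=1,\dots,i-1$ in turn. Let $(X,h)$ be a filling of size at most $s$ with no exits of colour less than $j$. It is enough to construct a filling $(X^+,h^+)$ with no exits of colour at most $j$, whose size is bounded and whose weight is at most a bounded multiple of $\nu(h)$. Here, and for the rest of the proof, numerical bounds may depend on $s$ and $j$, but not on $W$, $X$ or $h$.

Every exit $V$ of colour $j$ is new, and so has size at most $s$. Its cross-section has no exits of colour at most $j$, and so $(\ast_j)$ provides a morphism $g_V\colon V\to E_V$. We call $E_V$ the \emph{cap} of $V$. There are finitely many isomorphism types of $V$, and we choose $g_V$ and a bounded contraction for $E_V$ once for each type. Let $X^+$ be obtained by closing every exit $V$ of colour $j$ along $g_V$, using a separate copy of the cap each time. The new edges lead into the caps and no edge leads out, so there are no directed cycles.

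Since $g_V$ is injective on exits, every exit of a cap is joined to at most one exit of $X$. Thus an exit $U^+$ of $X^+$ either lies in a cap, or consists of a single exit $U$ of $X$ and at most $\operatorname{size}(U)$ exits of caps. It follows that the exits of $W$ remain distinct, that the new exits of $X^+$ have bounded size, and that each of them meets a bounded number of caps. Conversely, each cap meets a bounded number of exits.

The chains on the caps form a subcomplex $C(E)$ of $C(X^+)$, with a bounded contraction $\kappa$ that preserves each cap. The remaining cells are in bijection with those of $X$. Deleting the open exits of colour $j$ from $X$ leaves a deformation retract that is locally convex in $X^+$. Hence $\pi_1(X)\leqslant\pi_1(X^+)$, and the quotient $C(X^+)/C(E)$ is the complex induced from $C(X)$, which we also denote by $C(X)$. On the remaining cells, write the differential as $\partial_X+\delta$, where $\delta$ takes values in $C(E)$. From $\delta\partial_X+\partial\delta=0$ we see that
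\[
\Phi=\id-\kappa\delta\colon C(X)\to C(X^+)
\]
is a chain map splitting the quotient map. So $C(X^+)\cong C(X)\oplus C(E)$, and $X^+$ is invisible. As $\Phi$ is the identity on $C(W)$, the operator $h^+=\Phi h$ makes $X^+$ a filling.

We have $\delta=\sum_V\delta P_V$, summed over the exits of colour $j$, and $\delta P_V$ is induced by $g_V$ up to signs. For a new exit $U^+$ this gives
\[
\|P_{U^+}h^+\|\leqslant\|P_Uh\|+\sum_{E_V\text{ meets }U^+}\|\kappa\delta P_V\|\,\|P_Vh\|,
\]
where the first term is absent if $U^+$ lies in a cap. The norms $\|\kappa\delta P_V\|$ are bounded, the sum has a bounded number of terms, and each $V$ occurs for a bounded number of exits $U^+$. Hence $\nu(h^+)$ is at most a bounded multiple of $\nu(h)$.
\end{proof}

\subsection{The geometric series}

\begin{prop}\label{closing}
The statement $(\ast_i)$ holds for every $i\leqslant k$.
\end{prop}
\begin{proof}
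Assume $(\ast_j)$ for all $j<i$; for $i=1$ this is vacuous. Let $W_0$ be a coloured complex of dimension at most two with no exits of colour at most $i$.

\smallskip
\emph{Step 1: the graph of spaces.}
A \emph{marking} of a coloured complex assigns to each of its exits either an exit of $W_0$ or a blank symbol. We mark $W_0$ by the identity. Let $\mathcal L$ consist of $W_0$ and of one representative of each isomorphism class of marked coloured complexes that have dimension at most two, at most $s_i$ cells, and no exits of colour at most $i$. This is a finite set.

For every $W\in\mathcal L$, Lemma~\ref{caps} gives a filling $(X_W,h_W)$ of size at most $s_i$ with no exits of colour less than $i$. We choose these fillings so that
\begin{equation}\label{small}
\Big(\sum_{W\in\mathcal L}\nu(h_W)^r\Big)^{1/r}\leqslant\frac13.
\end{equation}
We extend the marking of $W$ to $X_W$ by making the new exits blank.

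An exit $V$ of colour $i$ in some $X_W$ is new. With the inherited marking, it therefore admits an isomorphism $f_V\colon V\to W_V$ to a member of $\mathcal L$. In the disjoint union of the complexes $X_W$, close every such exit along
\[
V\xrightarrow{\ f_V\ }W_V\subseteq X_{W_V}.
\]
Let $Y$ be the component of the result containing $W_0$, and discard the members of $\mathcal L$ that lie in other components.

A directed path that uses one of the new edges enters some $W_V$, and by Definition~\ref{filling}\eqref{f sink} it never leaves. So $Y$ has no directed cycles, and is a three-dimensional coloured complex with no exits of colour at most $i$. The inclusion $W_0\to Y$ is a morphism. It is injective on exits, since all the gluings respect markings. It remains to show that $Y$ is invisible.

\smallskip
\emph{Step 2: reduction to one operator.}
Let $Z_W$ be the deformation retract of $X_W$ obtained by deleting the open exits of colour $i$. Then $Y$ is a graph of spaces with vertex spaces $Z_W$, edge spaces $V$, and $\pi_1$-injective attaching maps. Let $\mathcal Z$, $\mathcal V$ and $\mathcal W$ be the disjoint unions of the spaces $Z_W$, $V$ and $W$, respectively. With $Y$ as the ambient complex, we have bounded chain maps
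\[
a\colon C(\mathcal V)\to C(\mathcal Z),\qquad f\colon C(\mathcal V)\to C(\mathcal W),\qquad\iota\colon C(\mathcal W)\to C(\mathcal Z).
\]
They are induced by the original attaching maps of the exits, by the isomorphisms $f_V$, and by inclusion. With suitable orientations,
\[
C(Y)=\cone(a-\iota f).
\]

On the other hand, $\cone(a)$ is the direct sum of the complexes induced from the $C(X_W)$. These have bounded contractions, and so $a$ is a bounded homotopy equivalence. The operators $h_W$ combine into a null-homotopy of $\iota$ in $\cone(a)$. Write it as $(h_0,T)$, where $T\colon C(\mathcal W)\to C(\mathcal V)$ has degree zero. Comparing components gives
\[
T\partial=\partial T\qquad\text{and}\qquad\iota=aT+\partial h_0+h_0\partial.
\]
Hence $a-\iota f$ is boundedly homotopic to $a(\id-Tf)$, and it suffices to show that the chain map $\id-Tf$ has a bounded inverse. We will prove that $A=fT$ has norm less than one. The inverse is then
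\[
\id+T\Big(\sum_{n\geqslant0}A^n\Big)f.
\]

\smallskip
\emph{Step 3: the norm of $A$.}
Let $T_V$ be the component of $T$ with values in $C(V)$. If $V$ is an exit of $X_W$, then $\|T_V\|=\|P_Vh_W\|$. So \eqref{small} implies that
\begin{equation}\label{small q}
\Big(\sum_V\|T_V\|^q\Big)^{1/q}\leqslant\frac13\qquad\text{for all }q\geqslant r.
\end{equation}

The vertices of the Bass--Serre tree are the lifts of the spaces $Z_W$ to $\widetilde Y$, and its edges are the lifts of the spaces $V$. Direct each edge from the side attached by $a$ to the side attached by $f$. The operator $T$ sends chains over a vertex to chains over the edges starting there, and $f$ sends chains over an edge to chains over its endpoint. Since $f_V$ is an isomorphism, the restriction of $f$ to each summand $C(V)$ is an isometry.

Choose a root of the tree. Let $\Pi_+$ and $\Pi_-$ be the coordinate projections of $C(\mathcal V)$ onto the edges that point away from and towards the root, respectively. They are not equivariant, and serve only for the estimate. Fix $p\in[r,r']$ and an $\ell^p$-chain $\xi\in C(\mathcal W)$.

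At most one edge pointing away from the root ends at any given vertex. Thus $f$ is an isometry on the image of $\Pi_+$, and \eqref{small q} with $q=p$ gives
\[
\|f\Pi_+T\xi\|_p\leqslant\|T\xi\|_p=\Big(\sum_V\|T_V\xi\|_p^p\Big)^{1/p}\leqslant\tfrac13\|\xi\|_p.
\]

At most one edge pointing towards the root starts at any given vertex. Let $\xi_V$ be the restriction of $\xi$ to the vertices at which such an edge exists and is a lift of $V$. The chains $\xi_V$ have disjoint supports, and $\Pi_-T_V\xi=\Pi_-T_V\xi_V$. H\"older's inequality and \eqref{small q} with $q=p'$ give
\[
\|f\Pi_-T\xi\|_p\leqslant\sum_V\|T_V\|\,\|\xi_V\|_p\leqslant\tfrac13\|\xi\|_p.
\]
Adding the two estimates yields $\|A\|\leqslant 2/3$.
\end{proof}

\begin{rmk}
Counting the new edges of $Y$ with signs defines a homomorphism $\phi\colon\pi_1(Y)\to\Z$, and $A$ raises the corresponding height by exactly one. So $\sum A^n$ is a Novikov series with respect to $\phi$, and makes formal sense whatever the weights of the fillings. The spheres with $N$ holes are needed only to make it converge in norm.
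\end{rmk}

\section{Invisible groups}

We can now prove the results stated in the introduction.

\begin{mainthm}[\ref{main lp}]
Let $W$ be a compact connected non-positively curved cube complex of dimension at most two, and let $r\in(1,2]$. The cubical subdivision of $W$ admits a local isometry to a compact connected non-positively curved cube complex $Y$ of dimension three such that $G=\pi_1(Y)$ satisfies
\[
\homol_n(G;\ell^p(G))=0=\homol^n(G;\ell^p(G))
\]
for all $n$ and all $p\in[r,r']$.
\end{mainthm}
\begin{proof}
Direct every edge of the subdivision from the centre of a cube to the centre of its face. Parallel edges receive the same direction, and there are no directed cycles. We obtain a coloured complex with no exits. By $(\ast_k)$, it admits a morphism to an invisible three-dimensional complex $Y$ with no exits at all. Thus $Y$ is a compact non-positively curved cube complex, and a classifying space for $G$.

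The complex $C(Y)$ computes $\homol_*(G;\ell^p(G))$, and it has a bounded contraction for every $p\in[r,r']$. The complex of $\ell^p$-cochains is dual to that of $\ell^{p'}$-chains, so the transposed contraction gives the vanishing of cohomology.
\end{proof}

\begin{mainthm}[\ref{main}]
There exists a compact connected non-positively curved cube complex $Y$ of dimension three such that zero does not lie in the spectrum of the Laplacian on the $\ell^2$-chains of $\widetilde Y$ in any degree. The group $\pi_1(Y)$ is of type $\typeF$ and $\ell^2$-invisible.
\end{mainthm}
\begin{proof}
Take $Y$ from the previous proof, with $W$ a point and $r=2$, and let $\kappa$ be a bounded contraction of $C(Y)$. For every $\ell^2$-chain $x$ we have
\[
\|x\|^2=\langle\kappa x,\partial^*x\rangle+\langle\kappa\partial x,x\rangle\leqslant\|\kappa\|\,\|x\|\,\big(\|\partial^*x\|+\|\partial x\|\big).
\]
Hence the Laplacian $\partial\partial^*+\partial^*\partial$ is bounded below by $1/(2\|\kappa\|^2)$. Moreover, $\kappa$ is bounded and equivariant, and so is given by matrices over the von Neumann algebra of $\pi_1(Y)$. These matrices contract the chain complex of $Y$ with coefficients in that algebra.
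\end{proof}

The passage to manifolds is the thickening argument of \cite{FarberWeinberger2001}.

\begin{maincor}[\ref{main manifold}]
For every $d\geqslant 6$ there exists a closed Riemannian $d$-manifold whose universal cover is $(d-4)$-connected and does not have zero in the spectrum of the Laplacian on forms of any degree.
\end{maincor}
\begin{proof}
Embed the complex $Y$ of Theorem~\ref{main} in $\R^{d+1}$. Let $R$ be a smooth regular neighbourhood of it, and let $M=\partial R$. By general position, the inclusion $M\to R\simeq Y$ is $(d-3)$-connected. Hence $M$ has fundamental group $G=\pi_1(Y)$, and $\widetilde M$ is $(d-4)$-connected.

The homology and cohomology of $R$ with coefficients in $\ell^2(G)$ vanish. By Poincar\'e--Lefschetz duality so does the homology of $(R,M)$, and by the long exact sequence of the pair so does that of $M$. Thus the cellular $\ell^2$-chain complex of $\widetilde M$ is exact. For any Riemannian metric on $M$, this is equivalent to zero not lying in the spectrum of the Laplacian on the forms of $\widetilde M$ in any degree \cite[Lemma 12.3]{Lueck2002}.
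\end{proof}

\end{document}
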